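\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\tor}{\mathbb T^d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sC}{\mathscr C}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Partial regularity for the FENE dumbbell model]{Partial regularity of weak solutions to the FENE dumbbell model of Warner type}
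\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a dilute solution of finitely extensible nonlinear elastic (FENE) dumbbells in an incompressible solvent on the torus $\mathbb T^d$, $d=2,3$. The springs obey Warner's law, and the Fokker--Planck equation has the full drag term and no centre-of-mass diffusion. For smooth data of arbitrary size, we prove that every suitable weak solution is smooth in the space variable outside a closed set all of whose time slices have measure zero. Almost every fluid particle avoids this set for all time. If $d=2$, every weak solution is suitable. If $d=3$, we construct suitable weak solutions.
\end{abstract}

\maketitle

\section{Introduction}

A small amount of dissolved polymer can change the flow of a liquid considerably, because the flow stretches the molecules and the stretched molecules pull on the liquid. In Warner's FENE dumbbell model \cite{Warner}, see also \cite{Bird}, a molecule is reduced to two beads and a spring. The vector $q$ between the beads lies in the ball $B\subset\R^d$ of radius $\sqrt b$ centred at the origin. The spring potential, the spring force and the Maxwellian are
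\[
U(s)=-\frac b2\log\Big(1-\frac{2s}b\Big),\qquad F(q)=\frac{bq}{b-|q|^2},\qquad M(q)=\frac{e^{-U(|q|^2/2)}}{\int_Be^{-U(|q'|^2/2)}\dd q'},
\]
where $b>2$. The velocity $u(t,x)$, the pressure $\pi(t,x)$ and the polymer density $\psi(t,x,q)\ge0$ satisfy
\begin{align}
\partial_tu+\Div(u\otimes u)+\nabla\pi&=\Delta u+\Div\tau(\psi),\qquad \Div u=0,\label{NS}\\
\partial_t\psi+u\cdot\nabla\psi+\Div_q\big((\nabla u)q\,\psi\big)&=\cL\psi:=\Div_q\Big(M\nabla_q\frac\psi M\Big)\label{FP}
\end{align}
for $t>0$ and $x\in\tor$, with no flux through $\partial B$ and with initial data $(u_0,\psi_0)$. The elastic stress is
\[
\tau(\psi)=\int_B\psi\,F(q)\otimes q\dd q .
\]
We have set the viscosity and the relaxation time equal to one. Other positive values only affect the constants in what follows.

Smooth solutions of \eqref{NS}--\eqref{FP} exist for a short time, see Zhang \& Zhang \cite{ZZ} and Masmoudi \cite{M08}, and Breit \& Mensah \cite{BM} for a compressible solvent. They are global near equilibrium \cite{M08}. In two dimensions, global smooth solutions for large data were obtained for simplified models in which the stress stays bounded. Examples are the corotational model \cite{LZZ,M08} and the model for rods of Constantin \& Masmoudi \cite{CM}. Global weak solutions were constructed by Lions \& Masmoudi \cite{LM} in the corotational case, by Barrett \& S\"uli \cite{BS} in the presence of centre-of-mass diffusion, and by Masmoudi \cite{M13} for \eqref{NS}--\eqref{FP} itself. The regularity of Masmoudi's solutions was left open, even for $d=2$. To our knowledge, it has not been shown that a large solution is smooth near even one point once the local existence time has passed.

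For the Navier--Stokes equations, such questions are the subject of the partial regularity theory of Scheffer \cite{Sch} and Caffarelli, Kohn \& Nirenberg \cite{CKN}. It has been extended to liquid crystals by Lin \& Liu \cite{LL}, to viscoelastic flows with diffusion of the deformation by Hynd \cite{Hynd}, and recently to a kinetic model of sprays by Duan, Shi, Wang \& Yu \cite{DSWY}. This theory does not cover \eqref{NS}--\eqref{FP}, for two reasons. First, \eqref{FP} does not smooth in $x$, so the regularity of $\psi$ at a point depends on the whole history of the particle found there. No smallness condition on a parabolic cylinder can imply it. Second, the energy bounds put $\tau(\psi)$ in the same space as $\nabla u$, so it cannot be treated as a force of lower order.

We prove partial regularity for \eqref{NS}--\eqref{FP} in dimensions two and three, with no restriction on the size of the data or on the polymer concentration. Theorem \ref{thm:main} states that a suitable weak solution is smooth in $x$ on an open set which has full measure at every time. For $d=2$ this applies to all weak solutions, including those of \cite{M13}.

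Our argument resembles the scheme of Breit \& Mensah \cite{BM}, which builds on \cite{M08}. They estimate the fluid for a given stress and the Fokker--Planck equation for a given velocity. They then combine bounds in a high norm with difference estimates in a low norm to obtain a contraction. Their small parameter is the length of the time interval. We keep the time interval arbitrary and use the radius of a tube around a particle path instead. In the tube we compare the solution with a flow which is affine in $x$. High order estimates for the linearised system produce a better affine flow (Theorem \ref{thm:high}). A difference estimate in the energy norm (Theorem \ref{thm:low}) then shows that the error contracts in a thinner tube.

The main obstacle is that the difference estimate of \cite{BM} for the Fokker--Planck equation needs a bound on $\psi$ in a weighted $L^2$ space. For a weak solution this bound degenerates exponentially from one particle to another. Theorem \ref{thm:diff} removes the obstacle. It joins the weighted $L^2$ distance to the entropy by a cut-off with doubly logarithmic growth, and the resulting inequality needs this bound for only one of the two solutions.

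Several other ideas are borrowed. Improving an affine approximation from scale to scale is the classical method of excess decay, see Evans \cite{Evans}. The comparison of a weak solution with a regular one follows the relative entropy method of Dafermos \cite{Daf}. Cylinders which follow a mollified flow were used by Vasseur \cite{Vas}. For the Navier--Stokes equations, Robinson \& Sadowski \cite{RS} deduced from partial regularity that almost every particle avoids the singular set. Here we prove the statement about particles first.

\section{Preliminaries and main result}

This section collects the notation and the known results that we use, and states the main theorems.

\subsection{Notations}
Throughout, $d\in\{2,3\}$, $\tor=\R^d/\mathbb Z^d$ and $Q_T=(0,T)\times\tor$. Functions on $\tor$ are identified with periodic functions on $\R^d$. We use $(\nabla u)_{ij}=\partial_ju_i$, and the divergence of a matrix is taken row by row. Balls in physical space are denoted by $\cB_s(x)$, and $\cB_s=\cB_s(0)$. We fix a radial mollifier $0\le\omega\in C_c^\infty(\cB_1)$ and put $\omega_s=s^{-d}\omega(\cdot/s)$.

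We write $f\lesssim g$ if $f\le Cg$. The constant may depend on $b,d,T$, the initial data, and the number $K$ when it occurs in the statement at hand. Other dependencies are indicated.

\subsection{Function spaces}
The spaces $L^2_M$ and $H^1_M$ have the norms given by
\[
\|g\|_M^2=\int_B\frac{g^2}M\dd q,\qquad \|g\|_{H^1_M}^2=\|g\|_M^2+\int_BM\Big|\nabla_q\frac gM\Big|^2\dd q.
\]
The embedding $H^1_M\subset L^2_M$ is compact, and the functions $M\phi$ with $\phi\in C^1(\overline B)$ are dense in $H^1_M$, see \cite{M08,BS}. We set $\mathcal X=C([0,T];L^2_M)\cap L^2(0,T;H^1_M)$. For $g\ge0$, the entropy and the Fisher information are
\[
S(g)=\int_B\Big(g\log\frac gM-g+M\Big)\dd q\ge0,\qquad I(g)=4\int_BM\Big|\nabla_q\sqrt{g/M}\Big|^2\dd q.
\]
Let $\delta(q)=\sqrt b-|q|$. Since $b>2$, we have Hardy's inequality \cite[Section 3]{M13}
\begin{equation}\label{hardy}
\int_B\frac g{\delta^2}\dd q\lesssim I(g)+\int_Bg\dd q.
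\end{equation}

\begin{lemma}\label{lem:stress}
We have $|\tau(g)|\lesssim\|g\|_M$ for $g\in L^2_M$. If $g\ge0$ and $\int_Bg\dd q\lesssim1$, then
\[
|\tau(g)|^2+S(g)^2\lesssim1+I(g),\qquad S(g)\lesssim\log(2+\|g\|_M^2).
\]
\end{lemma}

\begin{proof}
We have $|\tau(g)|\lesssim\int|g|/\delta$ and $\int M/\delta^2<\infty$. The bounds for $\tau$ therefore follow from the Cauchy--Schwarz inequality and \eqref{hardy}. The last bound is Jensen's inequality for the measure $g\dd q$. Next, \eqref{hardy} gives $\|g\|_{L^2(B)}\lesssim\|\sqrt g\|_{H^1(B)}^2\lesssim1+I(g)$, so $\int g\log g\lesssim\log(2+I(g))$ by Jensen's inequality. Finally, $\int g|\log M|\lesssim\int g/\delta\lesssim(1+I(g))^{1/2}$.
\end{proof}

For a ball $\cB$, the norm of $H^{-1/2}(\cB)$ is defined by duality with $C_c^\infty(\cB)\subset H^{1/2}(\R^d)$. Note that $L^{3/2}(\cB)\subset H^{-1/2}(\cB)$. We write $[\pi]_{\cB}=\inf_{c\in\R}\|\pi-c\|_{H^{-1/2}(\cB)}$.

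By $\sC^s=B^s_{\infty,\infty}$ we denote the H\"older--Zygmund spaces, and by $T_fg$ Bony's paraproduct. We use the following facts from \cite{Bony,BCD}. The solution operator of the inhomogeneous heat equation maps $L^\infty_t\sC^{s-2}$ to $L^\infty_t\sC^s$. If $s>\frac12$, then $\sC^s\cdot\sC^{s-1}\subset\sC^{s-1}$ and
\begin{equation}\label{para}
\|\chi fg-T_f(\chi g)-T_g(\chi f)\|_{\sC^{s+1/2}}\lesssim_s\|\chi\|_{\sC^{s+1}}\|f\|_{\sC^s}\|g\|_{\sC^s}.
\end{equation}
Indeed, $fg-T_fg-T_gf\in\sC^{2s}$, the operator $\chi-T_\chi$ maps $L^\infty$ to $\sC^{s+1}$, and $[T_\chi,T_f]$ gains half a derivative. For $f\in L^\infty$, the operator $T_f$ is bounded on every $\sC^s$. The proofs use only bounds on convolution kernels, so one factor may take values in $L^2_M$.

\subsection{Particle paths}\label{sec:flow}
We recall three results of DiPerna \& Lions \cite{DL}. Let $u\in L^2(0,T;H^1(\tor))$ be solenoidal.
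\begin{itemize}
\item There is a flow $X(t,a)$ such that $X(\cdot,a)$ is an integral curve of $u$ starting at $a$, for a.e.\ $a$. Each $X(t,\cdot)$ preserves Lebesgue measure and is invertible up to null sets. We write $f\circ X$ for $f(t,X(t,a))$.
\item If a bounded function $f$ solves $\partial_tf+\Div(fu)=G\in L^1(Q_T)$ with datum $f_0$, then $f\circ X=f_0+\int_0^tG\circ X\dd s$ a.e.
\item If solenoidal fields $u_n$ are bounded in $L^2_tH^1_x$ and converge to $u$ in $L^1(Q_T)$, then their flows $X_n$ converge to $X$ in measure.
\end{itemize}
In the last situation, preservation of measure implies $f\circ X_n\to f\circ X$ in $L^2$ for each $f\in L^2(Q_T)$, and likewise for the inverse flows. Hence $f_n\rightharpoonup f$ in $L^1$ or in $L^2$ implies $f_n\circ X_n\rightharpoonup f\circ X$ in the same space.

\subsection{Main result}
We assume from now on that
\begin{equation}\label{data}
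u_0\in C^\infty(\tor;\R^d),\quad\Div u_0=0,\qquad\psi_0\in C^\infty(\tor;L^2_M),\quad\psi_0\ge0.
\end{equation}

\begin{definition}\label{def:sol}
A pair $(u,\psi)$ is a \emph{weak solution} if (a)--(c) below hold for every $T>0$. It is \emph{suitable} if (d) holds as well. We abbreviate $\tau=\tau(\psi)$.
\begin{itemize}
\item[(a)] $u\in C_w([0,T];L^2(\tor))\cap L^2(0,T;H^1(\tor))$ is solenoidal.
\item[(b)] $\psi\ge0$, $\int_B\psi\dd q\in L^\infty(Q_T)$ and $I(\psi)\in L^1(Q_T)$.
\item[(c)] Equations \eqref{NS}--\eqref{FP} hold weakly with data $(u_0,\psi_0)$ and $\pi=\Delta^{-1}\Div\Div(\tau-u\otimes u)$. The test functions in \eqref{FP} belong to $C^1_c([0,\infty)\times\tor\times\overline B)$.
\item[(d)] For all $0\le\varphi\in C_c^\infty([0,\infty)\times\tor)$,
\begin{equation}\label{LEI}
\iint(\nabla u+\tau):\nabla(\varphi u)\le\int\frac{|u_0|^2}2\varphi(0)+\iint\Big(\frac{|u|^2}2(\partial_t\varphi+u\cdot\nabla\varphi)+\pi u\cdot\nabla\varphi\Big).
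\end{equation}
\end{itemize}
\end{definition}

The solutions of \cite{M13} satisfy (a)--(c). By Lemma \ref{lem:stress} and Sobolev's inequality,
\begin{equation}\label{integr}
\tau,\ S(\psi)\in L^2(Q_T),\qquad u\in L^4(0,T;L^3),\qquad\pi\in L^2(0,T;L^{3/2}).
\end{equation}
Thus all terms in \eqref{LEI} are finite. By approximation, test functions which are smooth in $x$ and of class $H^1$ in $t$ are admissible in \eqref{NS} and \eqref{LEI}.

We call $(t,x)\in[0,\infty)\times\tor$ \emph{regular} if $u$, $\psi$ and all their $x$-derivatives are continuous in a relative neighbourhood of $(t,x)$. Here $\psi$ is viewed as a function with values in $L^2_M$. The other points form the \emph{singular set}, which is closed.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and $b>2$, and let $(u,\psi)$ be a suitable weak solution with data \eqref{data}. For every $T>0$ there is an open set $\mathcal A_T\subset\tor$ of full measure such that the particle path starting at any $a\in\mathcal A_T$ is unique on $[0,T]$ and consists of regular points. For every $t\ge0$, the time slice of the singular set is closed and has Lebesgue measure zero.
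\end{theorem}

\begin{theorem}\label{thm:exist}
Assume \eqref{data}. Then a suitable weak solution exists. If $d=2$, every weak solution is suitable.
\end{theorem}

\begin{remark}
We do not decide whether the singular set can be non-empty, and we obtain no bound on its Hausdorff dimension.
\end{remark}

\section{Solving the Fokker--Planck equation along a particle path}\label{sec:FP}

Along a particle path, \eqref{FP} becomes
\begin{equation}\label{ode}
\partial_tg+\Div_q(\kappa q\,g)=\cL g,\qquad g(0)=g_0,
\end{equation}
with the no-flux condition understood weakly. In this section $\kappa$ and $\bar\kappa$ are trace-free matrix functions in $L^2(0,T)$, with norm $\|\cdot\|_2$. Initial values are taken from the compact set $\psi_0(\tor)\subset L^2_M$.

\begin{theorem}\label{thm:FP}
Problem \eqref{ode} has a unique solution $g=\Psi[\kappa,g_0]\in\mathcal X$. It is non-negative, conserves mass, and satisfies
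\begin{equation}\label{entropy}
\frac{\mathrm d}{\mathrm dt}S(g)+I(g)=\tau(g):\kappa,\qquad\int_0^T\big(I(g)+|\tau(g)|^2\big)\dd t\lesssim1+\|\kappa\|_2^2.
\end{equation}
If $\kappa_n\rightharpoonup\kappa$ in $L^2(0,T)$ and $g_{0,n}\to g_0$ in $L^2_M$, then $\Psi[\kappa_n,g_{0,n}]\to\Psi[\kappa,g_0]$ in $L^2(0,T;L^2_M)$. Every weak solution satisfies
\begin{equation}\label{rep}
(\psi\circ X)(\cdot,a)=\Psi\big[(\nabla u\circ X)(\cdot,a),\psi_0(a)\big]\qquad\text{for a.e. }a.
\end{equation}
Conversely, for any solenoidal $u\in L^2_tH^1_x$, formula \eqref{rep} defines a weak solution of \eqref{FP} with property {\rm(b)} of Definition \ref{def:sol}.
\end{theorem}

We prove this in Section \ref{sec:FPa}. The distance between two densities will be measured by
\begin{equation}\label{H}
H(g|\bar g)=\min\{1,\|g-\bar g\|_M^2\}\,(1+S(g)).
\end{equation}
The next two results are proved in Section \ref{sec:FPd}. It is essential that their constants do not depend on $\kappa$.

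\begin{theorem}\label{thm:diff}
Let $g=\Psi[\kappa,g_0]$. Let $\bar g\in\mathcal X$ solve $\partial_t\bar g+\Div_q(\bar\kappa q\bar g)=\cL\bar g+f$ with $f\in L^2(0,T;L^2_M)$, and assume $\sup_t\|\bar g\|_M\le K$. Put $e=\kappa-\bar\kappa$, $\sigma=\tau(g)-\tau(\bar g)$ and $H=H(g|\bar g)$. There is a continuous functional $\cH=\cH(g|\bar g)$, depending on $K$, such that $H\lesssim\cH\lesssim H$, the function $t\mapsto\cH$ is absolutely continuous, and
\begin{equation}\label{storage}
\frac{\mathrm d\cH}{\mathrm dt}+c\big(|\sigma|^2+H^2\big)\le\sigma:e+\frac12|e|^2+C(1+|\bar\kappa|^2)\cH+C\|f\|_M^2
\end{equation}
with $c,C>0$.
\end{theorem}

Given $\bar g=\Psi[\bar\kappa,\bar g_0]$, we define the linearised stress by $\cK[e]=\tau(h)$, where
\[
\partial_th+\Div_q(\bar\kappa q\,h)=\cL h-\Div_q(eq\,\bar g),\qquad h(0)=0.
\]

\begin{lemma}\label{lem:lin}
Let $\|\bar\kappa\|_2\le K$, $\bar g=\Psi[\bar\kappa,\bar g_0]$ and $g=\Psi[\bar\kappa+e,g_0]$. Then
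\begin{gather}
\sup_t\|g-\bar g\|_M\lesssim\|e\|_2+\|g_0-\bar g_0\|_M\qquad\text{if }\|e\|_2\le1,\label{lip}\\
|\cK[e](t)|^2\lesssim\int_0^t|e|^2\dd s,\label{volterra}\\
\|\tau(g)-\tau(\bar g)-\cK[e]\|_2\lesssim\|e\|_2^2+\|g_0-\bar g_0\|_M.\label{taylor}
\end{gather}
\end{lemma}

\subsection{A priori estimates}\label{sec:FPa}
Consider more generally $\partial_th+\Div_q(\kappa qh)=\cL h-\Div_qG+f$ with $G,f\in L^2(0,T;L^2_M)$. Testing with $h/M$ gives
\begin{equation}\label{basic}
\frac{\mathrm d}{\mathrm dt}\|h\|_M^2+\int_BM\Big|\nabla_q\frac hM\Big|^2\dd q\le C\big(|\kappa|^2\|h\|_M^2+\|G\|_M^2+\|f\|_M\|h\|_M\big).
\end{equation}
This is the estimate of \cite{M08} and \cite[Section 4]{BM}, written for a single particle. A Galerkin approximation and Gronwall's lemma yield existence and uniqueness in $\mathcal X$, and
\begin{equation}\label{exp}
\|\Psi[\kappa,g_0]\|_{\mathcal X}\lesssim\exp(C\|\kappa\|_2^2).
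\end{equation}
Testing \eqref{ode} with $1$ and with the negative part of $g/M$ gives conservation of mass and $g\ge0$.

Now test with $\log(g/M+s)$ and let $s\downarrow0$. The dissipation converges to $I(g)$ monotonically. The drift term converges to $\int M\kappa q\cdot\nabla_q(g/M)\dd q$, which equals $\tau(g):\kappa$ because $\nabla M=-MF$ and $\tr\kappa=0$. This proves the identity in \eqref{entropy}. The bound follows from Lemma \ref{lem:stress} and Young's inequality.

If $\kappa_n\rightharpoonup\kappa$, the solutions are relatively compact in $L^2(0,T;L^2_M)$ by \eqref{exp} and the Aubin--Lions lemma. We may therefore pass to the limit in \eqref{ode}, and uniqueness identifies the limit.

To prove \eqref{rep}, apply Section \ref{sec:flow} to the bounded functions $\int_B\psi\phi\dd q$, with $\phi$ in a countable dense subset of $C^1(\overline B)$. For a.e.\ $a$, the function $g=(\psi\circ X)(\cdot,a)$ then solves \eqref{ode} weakly with $\kappa=(\nabla u\circ X)(\cdot,a)\in L^2(0,T)$. It has bounded mass, and $I(g)\in L^1(0,T)$. Put $h=g-\Psi[\kappa,\psi_0(a)]$. Mollification in $q$ and Friedrichs' commutator lemma give
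\[
\partial_t|h|+\Div_q\big((\kappa q-F)|h|\big)\le\Delta_q|h|
\]
in the interior of $B$, with zero initial value. Take cut-offs $0\le\zeta_s\in C_c^\infty(B)$ with $\zeta_s=1$ on $\{\delta\ge s\}$ and $|\nabla^j\zeta_s|\lesssim\delta^{-j}$ for $j\le2$. Then
\[
\int_B|h(t)|\zeta_s\dd q\lesssim\int_0^T\!\!\int_{\{\delta<s\}}|h|\big(|\kappa|^2+\delta^{-2}\big)\dd q\dd t'.
\]
By \eqref{hardy} the right-hand side tends to zero with $s$. Hence $h=0$. The converse statement follows from \eqref{entropy} and the change of variables $x=X(t,a)$. This proves Theorem \ref{thm:FP}.\qed

\subsection{Difference estimates}\label{sec:FPd}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
Let $Z=\|g-\bar g\|_M^2$. We apply \eqref{basic} to $g-\bar g$, with drift $\bar\kappa$ and $G=eq\,g$, and obtain
\begin{equation}\label{Z}
\dot Z\le C\big((1+Z)|e|^2+|\bar\kappa|^2Z+\|f\|_M\sqrt Z\big).
\end{equation}
Moreover, $S(g)\lesssim\log(2+Z)$ by Lemma \ref{lem:stress}.

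Let $\beta\in(0,1)$. The function $1/((2+z)\log(2+z))$ is not integrable at infinity. So there are $N>1$ and $\vartheta\in C^1([0,\infty))$ such that
\[
\vartheta=0\text{ on }[0,1],\qquad\vartheta=1\text{ on }[N,\infty),\qquad0\le\vartheta'(z)\le\frac\beta{(2+z)\log(2+z)}.
\]
We define
\[
\cH=\vartheta(Z)S(g)+\frac{\beta Z}{1+Z}.
\]
By \eqref{entropy},
\[
\dot\cH=\vartheta(Z)\big(\tau(g):\kappa-I(g)\big)+\Big(\vartheta'(Z)S(g)+\frac\beta{(1+Z)^2}\Big)\dot Z.
\]
The coefficient of $\dot Z$ lies between $0$ and $C\beta/(1+Z)$, with $C$ independent of $\beta$. In view of \eqref{Z}, we can fix $\beta$ so small that
\begin{equation}\label{Hdot}
\dot\cH+\vartheta I(g)\le\vartheta\,\tau(g):\kappa+\tfrac14|e|^2+C(1+|\bar\kappa|^2)H+C\|f\|_M^2.
\end{equation}
This fixes $N$. Since $S(g)\lesssim1$ when $Z\le N$, the quantities $\cH$ and $H$ are comparable.

Next we write
\[
\vartheta\,\tau(g):\kappa=\sigma:e-(1-\vartheta)\sigma:e+\vartheta\,\tau(g):\bar\kappa+\vartheta\,\tau(\bar g):e.
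\]
We have $\vartheta\le H$ and $|\tau(\bar g)|\lesssim1$. Lemma \ref{lem:stress} gives
\begin{equation}\label{regimes}
(1-\vartheta)\big(|\sigma|^2+H^2\big)\lesssim H,\qquad\vartheta\big(|\tau(g)|^2+|\sigma|^2+H^2\big)\lesssim H+\vartheta I(g).
\end{equation}
Young's inequality therefore yields
\[
\vartheta\,\tau(g):\kappa\le\sigma:e+\tfrac14|e|^2+\tfrac12\vartheta I(g)+C(1+|\bar\kappa|^2)H.
\]
We insert this in \eqref{Hdot}. By \eqref{regimes}, the remaining term $\frac12\vartheta I(g)$ on the left controls $|\sigma|^2+H^2$ up to a multiple of $H$. This gives \eqref{storage}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lin}]
Estimates \eqref{lip} and \eqref{volterra} follow from \eqref{basic}, \eqref{exp} and Lemma \ref{lem:stress}. The function $g-\bar g-h$ solves the equation with drift $\bar\kappa$, with $G=eq(g-\bar g)$ and with datum $g_0-\bar g_0$. If $\|e\|_2\le1$, then \eqref{taylor} follows from \eqref{basic} and \eqref{lip}. If $\|e\|_2>1$, each of the three terms on the left of \eqref{taylor} has norm at most $C\|e\|_2\le C\|e\|_2^2$, by \eqref{entropy} and \eqref{volterra}.
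\end{proof}

\section{Estimating the fluid system in a tube}\label{sec:fluid}

We fix $T>0$ and a suitable weak solution, and compare the latter with affine flows.

\begin{definition}
A \emph{frame} is a field $\ell(t,x)=\dot\xi(t)+\kappa(t)(x-\xi(t))$ with $\xi\in H^2(0,T;\R^d)$, $\kappa\in H^1(0,T;\R^{d\times d})$ and $\tr\kappa=0$. Its acceleration is $A=\partial_t\ell+\ell\cdot\nabla\ell$, and its polymer density is $\bar g=\Psi[\kappa,\psi_0(\xi(0))]$. Let $\dot\Phi=\kappa\Phi$ and $\Phi(0)=\mathrm{Id}$. The \emph{tube} of radius $r$ is
\[
\cZ(\ell,r)=\{(t,\xi(t)+r\Phi(t)y):\ 0\le t<T,\ y\in\cB_1\}.
\]
\end{definition}

We assume that $r\le1$ and $\|\kappa\|_2\le K$. Then $\det\Phi=1$, and $\Phi^{\pm1}$ has operator norm at most $e^{K\sqrt T}$. We use the coordinates $(t,y)$ defined by $x=\xi+r\Phi y$, and take all spatial norms and convolutions in $y$. Put
\[
D=r\nabla_x=\Phi^{-\top}\nabla_y,\qquad w=\frac{u-\ell}r,\qquad\sigma=\tau(\psi)-\tau(\bar g),\qquad H=H(\psi|\bar g).
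\]
Then $\nabla_xu=\kappa+Dw$, and particles move according to $\dot y=\Phi^{-1}w$. Equation \eqref{NS} becomes
\begin{equation}\label{weq}
r^2\big(\partial_tw+\kappa w+D\cdot(w\otimes w)\big)+rA+D\pi=D\cdot(Dw+\sigma),\qquad D\cdot w=0.
\end{equation}
The \emph{excess} of the solution in the tube is
\begin{equation}\label{excess}
\begin{aligned}
E(\ell,r)={}&r^{3/2}+\|u_0-\ell(0)\|_{L^\infty(\cB_1)}^2+\esssup_{t<T}\int_{\cB_1}\big(r^2|w|^2+H\big)\dd y\\
&+\int_0^T\Big(\|w\|_{H^1(\cB_1)}^2+\|(\sigma,H)\|_{L^2(\cB_1)}^2+[\pi]_{\cB_1}^2+r^2\|A\|_{L^\infty(\cB_1)}^2\Big)\dd t.
\end{aligned}
\end{equation}
The first result splits $w$ and $\pi$ into a part which is bounded in a high norm and a part which is small in a low norm.

\begin{theorem}\label{thm:high}
For every $\eta\in(0,\frac14)$ there is $\varepsilon=\varepsilon(\eta,K)\in(0,1)$ with the following property. If $E=E(\ell,r)\le\varepsilon$, then $m=w*\omega_\eta$ and $p=\pi*\omega_\eta$ satisfy
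\begin{gather}
\sup_tr^2\|m\|_{C^1}^2+\int_0^T\big(\|m\|_{C^2}^2+\|\nabla_yp\|_{L^\infty}^2+r^4\|\partial_tm+\kappa m\|_{C^1}^2\big)\dd t\lesssim E,\label{smooth}\\
\int_0^T\big(\|w-m\|_{H^{1/2}}^2+\|\pi-p\|_{H^{-1/2}}^2\big)\dd t\lesssim\eta E.\label{rough}
\end{gather}
The norms are taken over $\cB_{1/4}$, and the constants are independent of $\eta$ and $r$.
\end{theorem}

The second result recovers the excess from low norms in a wider tube, up to superlinear terms.

\begin{theorem}\label{thm:low}
Let $V=\int_0^T\big(\|w\|_{H^1(\cB_2)}^2+\|H\|_{L^2(\cB_2)}^2\big)\dd t$. Then
\begin{align*}
E(\ell,r)\lesssim{}&r^{3/2}+\|u_0-\ell(0)\|_{L^\infty(\cB_2)}^2+V^{3/2}+V^2\\
&+\int_0^T\Big(\|w\|_{H^{1/2}(\cB_2)}^2+[\pi]_{\cB_2}^2+r^2\|A\|_{L^\infty(\cB_2)}^2\Big)\dd t.
\end{align*}
\end{theorem}

Sections \ref{sec:high} and \ref{sec:low} contain the two proofs.

\subsection{A priori estimates}\label{sec:high}
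We will use repeatedly that $r\le E^{2/3}$. Let $\cK$ be the linearised stress at $(\kappa,\bar g)$. It acts in $t$ for fixed $y$, so it commutes with $\nabla_y$.

\emph{Step 1. Linearisation of the stress.} We claim that
\begin{equation}\label{eulerlin}
\Big\|\int\phi\,\sigma\dd y-\cK\Big[\int\phi\,Dw\dd y\Big]\Big\|_2\lesssim\|\phi\|_{C^1}E^{2/3}\qquad\text{for }\phi\in C_c^1(\cB_{3/4}).
\end{equation}
The issue is that particles may enter the tube with an uncontrolled history. Let $Y(t,z)$ be the particle path with $Y(0,z)=z$, written in the coordinate $y$. The map $Y(t,\cdot)$ preserves measure. Hence the distance travelled inside the tube satisfies
\[
L(z):=\int_0^T|\dot Y|\,\mathbf 1_{\{|Y|<1\}}\dd t,\qquad\int_{\R^d}L^2\dd z\lesssim E.
\]
Let $\mathcal G=\{z\in\cB_{3/4}:L(z)<\frac14\}$. Paths starting in $\mathcal G$ stay in $\cB_1$. We have
\[
|\phi(Y(t,z))-\phi(z)\mathbf 1_{\mathcal G}(z)|\lesssim\|\phi\|_{C^1}L(z)\,\mathbf 1_{\{|Y(t,z)|<1\}}.
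\]
This is clear if $L(z)\ge\frac14$. Otherwise $\phi(z)\mathbf 1_{\mathcal G}(z)=\phi(z)$, and it follows by differentiating $\phi(Y)$. For $f=\sigma$ and $f=Dw$, the Cauchy--Schwarz inequality in $z$ now gives
\[
\Big\|\int\phi f\dd y-\int_{\mathcal G}\phi(z)\,f\circ Y\dd z\Big\|_2\lesssim\|\phi\|_{C^1}E.
\]
On the other hand, \eqref{rep} and \eqref{taylor} give
\[
\int_{\mathcal G}\|\sigma\circ Y-\cK[Dw\circ Y]\|_2\dd z\lesssim\int_{\mathcal G}\big(\|Dw\circ Y\|_2^2+r\big)\dd z\lesssim E+r.
\]
Since $\cK$ is bounded on $L^2(0,T)$, this proves \eqref{eulerlin}.

Mollifying \eqref{weq}, we find on $\cB_{1/2}$ that
\begin{equation}\label{meq}
r^2(\partial_tm+\kappa m)+Dp=D\cdot\big(Dm+\cK[Dm]\big)+f,\qquad D\cdot m=0,
\end{equation}
where
\[
f=-rA+D\cdot\big(\sigma*\omega_\eta-\cK[Dm]-r^2(w\otimes w)*\omega_\eta\big).
\]
We apply \eqref{eulerlin} to translates of derivatives of $\omega_\eta$. Since $A$ is affine in $y$ and $r^2\|w\|_{L^2(\cB_1)}^2\le E$, we obtain
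\[
\|f\|_{L^2_tH^5(\cB_{1/2})}\le CE^{1/2}+C_\eta E^{2/3}\lesssim E^{1/2}
\]
if $\varepsilon$ is small. The function $rw(0)=u_0-\ell(0)$ is bounded by $E^{1/2}$ on $\cB_1$, and its $y$-derivatives of order at least two are $O(r^2)$. Thus, on $\cB_{1/2}$,
\begin{equation}\label{start}
r^2\|m(0)\|_{H^5}^2+\sup_tr^2\|m\|_{L^2}^2+\int_0^T\big(\|m\|_{H^1}^2+[p]^2+\|f\|_{H^5}^2\big)\dd t\lesssim E.
\end{equation}
By \eqref{meq}, the field $m$ is of class $H^1$ in time with values in smooth functions of $y$. This justifies the following calculations.

\emph{Step 2. The velocity.} Let $\Omega=Dm-(Dm)^\top$. We have $D\partial_tm=\partial_tDm+(Dm)\kappa$. Hence
\[
r^2\partial_t\Omega-D\cdot D\Omega=G-G^\top,\qquad G=D\big(D\cdot\cK[Dm]+f\big)-r^2\big((Dm)\kappa+\kappa Dm\big).
\]
Let $\chi(y)$ be a cut-off supported in a ball $\cB\subset\cB_{1/2}$. We apply $\nabla_y^j$, test with $\chi^2\nabla_y^j\Omega$, and integrate by parts once in the first term of $G$. This gives
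\begin{align*}
r^2\frac{\mathrm d}{\mathrm dt}\|\chi\nabla_y^j\Omega\|_{L^2}^2+c\|\chi\nabla_y^{j+1}\Omega\|_{L^2}^2\le C\Big(&\|\chi\cK[\nabla_y^{j+1}Dm]\|_{L^2}^2+|\kappa|^2r^2\|\chi\nabla_y^j\Omega\|_{L^2}^2\\
&+\|m\|_{H^{j+1}(\cB)}^2+\|f\|_{H^j(\cB)}^2\Big).
\end{align*}
The elliptic equation $D\cdot Dm=D\cdot\Omega$ and \eqref{volterra} yield
\begin{align*}
\|\chi\nabla_y^{j+2}m\|_{L^2}&\lesssim\|\chi\nabla_y^{j+1}\Omega\|_{L^2}+\|m\|_{H^{j+1}(\cB)},\\
\|\chi\cK[\nabla_y^{j+1}Dm](t)\|_{L^2}^2&\lesssim\int_0^t\|\chi\nabla_y^{j+2}m\|_{L^2}^2\dd s.
\end{align*}
By Gronwall's lemma,
\[
\sup_tr^2\|\chi\nabla_y^j\Omega\|_{L^2}^2+\int_0^T\|\chi\nabla_y^{j+2}m\|_{L^2}^2\dd t\lesssim E+\int_0^T\|m\|_{H^{j+1}(\cB)}^2\dd t.
\]
We use this for $j=0,\dots,4$ on shrinking balls, starting from \eqref{start}. With one more application of the elliptic equation for $m$, we arrive at
\[
\sup_tr^2\|m\|_{H^5(\cB_{1/3})}^2+\int_0^T\|m\|_{H^6(\cB_{1/3})}^2\dd t\lesssim E.
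\]

\emph{Step 3. The pressure.} The divergence of \eqref{meq} reads
\[
D\cdot Dp=D\cdot\big(D\cdot\cK[Dm]+f\big)-2r^2\tr(\kappa Dm).
\]
By Step 2, the right-hand side is $O(E^{1/2})$ in $L^2_tH^2(\cB_{1/3})$. Interior elliptic estimates and \eqref{start} show that $\nabla_yp$ is $O(E^{1/2})$ in $L^2_tH^3(\cB_{1/4})$. Now \eqref{smooth} follows from \eqref{meq} and Sobolev's embedding.

\emph{Step 4. The remainders.} The bound for $w-m$ in \eqref{rough} follows by interpolation between $L^2$ and $H^1$. The pressure satisfies
\[
D\cdot D\pi=D\cdot(D\cdot\sigma)-r^2D\cdot\big(D\cdot(w\otimes w)+2\kappa w\big)-r^2\tr\kappa^2.
\]
Let $\pi_1$ and $\pi_2$ be the Newtonian potentials, for the operator $D\cdot D$, of the first and second terms, with $\sigma$ and $w$ set to zero outside $\cB_1$. The Calder\'on--Zygmund inequality gives
\[
\|\pi_1\|_{L^2}\lesssim\|\sigma\|_{L^2(\cB_1)},\qquad\|\pi_2\|_{L^{3/2}(\cB_1)}\lesssim r^2\|w\|_{L^2(\cB_1)}\big(\|w\|_{L^6(\cB_1)}+|\kappa|\big).
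\]
In particular, $\pi_2$ is $O(rE^{1/2})$ in $L^2_tH^{-1/2}(\cB_1)$.

The rest $\pi_3=\pi-\pi_1-\pi_2$ solves $D\cdot D\pi_3=-r^2\tr\kappa^2=-rD\cdot A$ in $\cB_1$. Up to a constant, its norm in $L^2(\cB_{3/4})$ is therefore bounded by $C([\pi_3]_{\cB_1}+r\|A\|_{L^\infty(\cB_1)})$. So $\pi-\pi_2$ is $O(E^{1/2})$ in $L^2_tL^2(\cB_{3/4})$, up to a function of time. Mollification changes an $L^2$ function by at most $C\eta^{1/2}$ times its norm in $H^{-1/2}$. This gives \eqref{rough} once $\varepsilon$ is so small that $r^2\le\eta$, and Theorem \ref{thm:high} is proved.\qed

\subsection{Difference estimate}\label{sec:low}
Fix $\chi\in C_c^\infty(\cB_2)$ with $0\le\chi\le1$ and $\chi=1$ on $\cB_1$. Let $\varphi$ be the product of $\chi^2(y)$ and a cut-off in time. We combine \eqref{LEI} with \eqref{NS} tested by $\varphi\ell$. The matrix $\kappa+\tau(\bar g)$ may be subtracted from the total stress, since it does not depend on $x$. In integrated form, starting from $t=0$, we obtain
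\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int\frac{r^2}2\chi^2|w|^2+\int\chi^2(Dw+\sigma):Dw\le{}&C\int\chi\big(r^2|w|^2+|Dw|+|\sigma|\big)|w|\\
&+\int\pi\,w\cdot D\chi^2-\int\chi^2w\cdot(r^2\kappa w+rA).
\end{align*}
By \eqref{rep}, Theorem \ref{thm:diff} applies along a.e.\ particle path $Y$, with $e=Dw\circ Y$ and $f=0$. We multiply \eqref{storage} by $\chi^2(Y)$ and integrate over the particles, which is allowed by \eqref{integr}. The result is
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int\chi^2\cH+c\int\chi^2\big(|\sigma|^2+H^2\big)\le{}&\int\chi^2\Big(\sigma:Dw+\frac12|Dw|^2\Big)\\
&+C(1+|\kappa|^2)\int\chi^2\cH+C\int\chi H|w|.
\end{align*}
When the two inequalities are added, the terms $\sigma:Dw$ cancel.

Put $\mathcal E(t)=\int\chi^2(\frac12r^2|w|^2+\cH)\dd y$. The inequalities show that $\mathcal E$ is essentially bounded. Since $\psi_0$ is Lipschitz, $\mathcal E(0)\lesssim r^2+\|u_0-\ell(0)\|^2_{L^\infty(\cB_2)}$. The term $\chi(|Dw|+|\sigma|)|w|$ is absorbed at the cost of $C\|w\|_{L^2(\cB_2)}^2$. As $\int w\cdot D\chi^2=0$, we have
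\[
\Big|\int\pi\,w\cdot D\chi^2\Big|\lesssim[\pi]_{\cB_2}\|w\|_{H^{1/2}(\cB_2)}.
\]
For the cubic terms, H\"older's inequality gives
\[
\int\chi\big(r^2|w|^2+H\big)|w|\lesssim\mathcal E^{1/2}\Big(\|w\|_{L^4(\cB_2)}^2+\|H\|_{L^2(\cB_2)}^{1/2}\|w\|_{L^4(\cB_2)}\Big).
\]
The time integral of the right-hand side is at most $C(\esssup\mathcal E)^{1/2}(V+V^{3/4})$. Gronwall's lemma and Young's inequality now bound
\[
\esssup_t\mathcal E+\int_0^T\!\!\int\chi^2\big(|Dw|^2+|\sigma|^2+H^2\big)
\]
by the right-hand side in Theorem \ref{thm:low}. The other terms of \eqref{excess} are dominated by that right-hand side directly.\qed

\section{The coupled system}

We now combine the two estimates of Section \ref{sec:fluid}. They show that a small excess contracts, which leads to H\"older continuity in the tube. We then verify the smallness for almost every particle and pass to higher derivatives.

\begin{lemma}\label{lem:contract}
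For every $K$ there are $\theta\in(0,\frac1{24})$ and $\varepsilon_0>0$ with the following property. Let $\|\kappa\|_2\le K$, $E=E(\ell,r)\le\varepsilon_0$ and $y_0\in\cB_{1/8}$. Then there is a frame $\ell'$ such that
\begin{gather}
E(\ell',\theta r)\le\theta^{4/3}E,\label{decay}\\
\|\kappa'-\kappa\|_2+\sup_t\|\bar g'-\bar g\|_M+\sup_{\cZ(\ell,r)}|\ell'-\ell|\lesssim E^{1/2}.\label{incr}
\end{gather}
Moreover, $\cZ(\ell',\theta r/8)$ contains all points of $\cZ(\ell,r)$ with $|y-y_0|<\theta/16$.
\end{lemma}

\begin{proof}
We choose $\theta$, $\eta$ and $\varepsilon_0$ in this order at the end. With $m$ and $p$ from Theorem \ref{thm:high}, set
\[
m_1(t,y)=m(t,y_0)+\nabla_ym(t,y_0)(y-y_0),\qquad\ell'=\ell+rm_1.
\]
Let $\xi'$ be the integral curve of $\ell'$ starting at $\xi(0)+ry_0$. Then $\ell'$ is a frame with $\kappa'=\kappa+Dm(\cdot,y_0)$. Estimate \eqref{incr} follows from \eqref{smooth} and \eqref{lip}. In particular, we may assume $\|\kappa'\|_2\le K+1$.

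In the coordinate $y$, the flow of $\ell'$ solves $\dot y=\Phi^{-1}m_1$. By \eqref{smooth}, it consists of affine maps $\Gamma_t$ whose coefficients differ from those of the identity by $O(E^{1/2})$. The coordinate $y'$ of $\cZ(\ell',\theta r)$ is given by $y=\Gamma_t(y_0+\theta y')$. For small $\varepsilon_0$, this proves the last assertion. It also shows that $|y'|<2$ implies $y\in\cB_{3\theta}(y_0)\subset\cB_{1/4}$.

We estimate the terms of Theorem \ref{thm:low} for $(\ell',\theta r)$, with norms in $y'$. We split
\[
w'=\frac{m-m_1}\theta+\frac{w-m}\theta,\qquad\pi=p+(\pi-p).
\]
Taylor's formula, \eqref{smooth} and \eqref{rough} give
\[
\int_0^T\big(\|w'\|_{H^{1/2}(\cB_2)}^2+[\pi]_{\cB_2}^2\big)\dd t\le C\theta^2E+C_\theta\eta E.
\]
The new acceleration is $A'=A+r\big(\partial_tm_1+\kappa m_1+(Dm_1)m_1\big)$. Here $\partial_tm_1+\kappa m_1$ is the first order Taylor polynomial of $\partial_tm+\kappa m$. So \eqref{smooth} yields
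\[
\int_0^T(\theta r)^2\|A'\|_{L^\infty(\cB_2)}^2\dd t\le C\theta^2E.
\]
Mollification preserves affine functions. Hence $\ell'(0)$ is the first order Taylor polynomial at $\xi'(0)$ of the mollification of $u_0$ at scale $\eta r$. This gives $\|u_0-\ell'(0)\|_{L^\infty(\cB_2)}\lesssim r^2$.

Finally, $S(\psi)\lesssim1+H$ by Lemma \ref{lem:stress}. Together with \eqref{H} and \eqref{incr}, this gives $H'\lesssim H+E$. Thus $V'\le C_\theta E$, and Theorem \ref{thm:low} yields
\[
E(\ell',\theta r)\le\big(C\theta^{3/2}+C_\theta\eta+C_\theta E^{1/2}\big)E.
\]
We choose $\theta$, then $\eta$, and then $\varepsilon_0\le\varepsilon(\eta,K)$ so that each term in the bracket is at most $\frac13\theta^{4/3}$.
\end{proof}

Let $\mathcal O\subset[0,\infty)\times\tor$ be the relatively open set of points near which $u$ is bounded and $\psi$ belongs to $L^\infty_t\sC^{2/3}_x(L^2_M)$.

\begin{lemma}\label{lem:eps}
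For every $K$ there is $\varepsilon_1>0$ such that $\|\kappa\|_2\le K$ and $E(\ell,r)\le\varepsilon_1$ imply $\cZ(\ell,r/8)\subset\mathcal O$.
\end{lemma}

\begin{proof}
Fix $(t,x)\in\cZ(\ell,r/8)$. We apply Lemma \ref{lem:contract} repeatedly, with the constants belonging to $K+1$. At each step we take a rational $y_0\in\cB_{1/8}$ within distance less than $\theta/16$ of the current coordinate of $(t,x)$. We obtain frames $\ell_k$ and radii $r_k=\theta^kr$ with
\[
E(\ell_k,r_k)\le\theta^{4k/3}\varepsilon_1,\qquad(t,x)\in\cZ(\ell_k,r_k/8).
\]
The increments \eqref{incr} are summable, so the bound $\|\kappa_k\|_2\le K+1$ persists if $\varepsilon_1$ is small.

As $(t,x)$ varies, only countably many frames occur. Hence, for $t$ outside a fixed null set,
\begin{equation}\label{camp}
\fint_{\cB_{cr_k}(x)}\Big(|u(t)-\ell_k(t)|^2+\min\{1,\|\psi(t)-\bar g_k(t)\|_M^2\}\Big)\lesssim\theta^{4k/3},
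\end{equation}
where $c=c(K,T)>0$. By \eqref{incr}, the sequences $\ell_k(t,x)$ and $\bar g_k(t)$ converge at the rate $\theta^{2k/3}$, and their limits are bounded uniformly in $(t,x)$. By \eqref{camp}, the limits equal $u(t,x)$ and $\psi(t,x)$ for a.e.\ $x$.

If $cr_{k+1}\le|x-x'|<cr_k$, the balls in \eqref{camp} for $x$ and $x'$ share a fixed fraction of their volume. The two corresponding densities $\bar g_k(t)$ are bounded, so they differ by at most $C\theta^{2k/3}$. Therefore $\|\psi(t,x)-\psi(t,x')\|_M\lesssim(|x-x'|/r)^{2/3}$.
\end{proof}

\begin{lemma}\label{lem:ae}
For a.e.\ $a\in\tor$ we have $(t,X(t,a))\in\mathcal O$ for all $t\ge0$.
\end{lemma}

\begin{proof}
It suffices to consider $t<T$ for a fixed $T$. In this proof, constants may depend on the solution. We write $\langle f\rangle_R$ for the mean of $f(t,\cdot)$ over $\cB_R(X(t,a))$, where $R\le1$.

\emph{Step 1. Averages along particle paths.} Let $\kappa_a=(\nabla u\circ X)(\cdot,a)$. Split $\pi=\pi^\tau+\pi^u$ with $\pi^\tau=\Delta^{-1}\Div\Div\tau$. The vector $W=(\nabla u,\tau,\pi^\tau,S(\psi))$ belongs to $L^2(Q_T)$. Since the flow preserves measure and translations are continuous,
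\begin{equation}\label{leb}
\int_0^T\Big\langle|W-W\circ X|^2+\frac{|u-\dot X-\kappa_a(x-X)|^2}{R^2}+\min\{1,\|\psi-\psi\circ X\|_M^2\}\Big\rangle_R\dd t\to0
\end{equation}
in $L^1(\mathrm da)$ as $R\to0$.

Next we use \eqref{LEI} with a cut-off at scale $R$ centred at $X(t,a)$. This gives
\[
\esssup_t\langle|u|^2\rangle_R\lesssim1+\frac1R\int_0^T\Big(|\dot X|^3+\big\langle1+|u|^3+|\pi|^{3/2}+|\nabla u|^2+|\tau|^2\big\rangle_{2R}\Big)\dd t.
\]
By \eqref{integr},
\begin{equation}\label{kin}
\int_{\tor}\esssup_t\langle|u|^2\rangle_R\dd a\lesssim R^{-1}.
\end{equation}

Finally, put $P_R=\inf_c\langle|\pi^u-c|^{3/2}\rangle_R^{2/3}$. We have $-\Delta\pi^u=\Div\Div(v\otimes v)$ with $v=u-\langle u\rangle_R$. We split $\pi^u$ in $\cB_R(X)$ into a Calder\'on--Zygmund part and a harmonic part. For $\lambda\le\frac12$ this yields
\[
P_{\lambda R}\le C\lambda P_R+C_\lambda\langle|v|^3\rangle_R^{2/3}\le C\lambda P_R+C_\lambda R\,\langle|u|^2\rangle_R^{1/2}\langle|\nabla u|^2\rangle_R^{1/2}.
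\]
Fix $\lambda$ with $C\lambda\le\frac12$. The quantity $\mathcal P(R)=\int\|P_R\|_2\dd a$ is finite by \eqref{integr}. By \eqref{kin}, it satisfies $\mathcal P(\lambda R)\le\frac12\mathcal P(R)+CR^{1/2}$. Hence $\mathcal P(\lambda^k)\to0$.

We conclude that there is a sequence $R\to0$ along which, for a.e.\ $a$, we have \eqref{leb} and
\begin{equation}\label{leb2}
\|P_R\|_2\to0,\qquad R^{3/2}\esssup_t\langle|u|^2\rangle_R\to0.
\end{equation}

\emph{Step 2. The frame.} Fix such an $a$ for which \eqref{rep} holds and $\dot X,\kappa_a\in L^2(0,T)$. Constants may now depend on $a$. Put $K=\|\kappa_a\|_2$ and $r=\frac14e^{-K\sqrt T}R$. Extend $\kappa_a$ by zero and let $\kappa$ be its mollification in time at scale $R$. Then
\[
\|\kappa\|_2\le K,\qquad\|\kappa-\kappa_a\|_2\to0,\qquad\|\kappa\|_\infty\lesssim R^{-1/2},\qquad\|\dot\kappa\|_2\lesssim R^{-1}.
\]
Define
\[
v_R(t)=(u*\omega_R)(t,X(t,a)),\qquad\ell=v_R+\kappa(x-X),
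\]
and let $\xi$ be the integral curve of $\ell$ starting at $a$. By \eqref{leb}, $\|v_R-\dot X\|_2=o(R)$, and so $\sup_t|\xi-X|=o(R)$. For small $R$, the path $X$ thus lies in $\cZ(\ell,r/8)$, and $\cZ(\ell,2r)$ lies in $\{|x-X|<R\}$.

Equation \eqref{NS} gives
\[
\dot v_R=\int\big(\nabla u+\tau-\pi\,\mathrm{Id}-(u-v_R)\otimes(u-\dot X)\big)(\nabla\omega_R)(X-x)\dd x.
\]
Constants may be subtracted inside the bracket. Consequently,
\[
R|\dot v_R|\lesssim\langle|W-W\circ X|\rangle_R+P_R+\langle|u|^2\rangle_R^{1/2}\langle|u-\dot X|^2\rangle_R^{1/2}.
\]
The last factor is $O(R)$ in $L^2(0,T)$. So $R\|\dot v_R\|_2\to0$ by \eqref{leb} and \eqref{leb2}. In particular, $\ell$ is a frame. Its acceleration is
\[
A=\dot v_R+\kappa(v_R-\dot X)+(\dot\kappa+\kappa^2)(x-X),
\]
and therefore $r^2\int_0^T\|A\|_{L^\infty(\cB_2)}^2\dd t\to0$.

We check the remaining terms in Theorem \ref{thm:low}. By \eqref{leb} and \eqref{leb2}, both $\|w\|_{H^1(\cB_2)}$ and $[\pi]_{\cB_2}$ tend to zero in $L^2(0,T)$. Also $\|u_0-\ell(0)\|_{L^\infty(\cB_2)}\lesssim R^{1/2}$. Let $g_a=(\psi\circ X)(\cdot,a)$. Its entropy is bounded in time, and $\sup_t\|\bar g-g_a\|_M\to0$ by \eqref{lip}. Hence
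\[
H\lesssim|S(\psi)-S(g_a)|+\min\{1,\|\psi-g_a\|_M^2\}+\|\bar g-g_a\|_M^2
\]
tends to zero in $L^2((0,T)\times\cB_2)$. Theorem \ref{thm:low} shows that $E(\ell,r)\to0$, and Lemma \ref{lem:eps} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1. The velocity is Lipschitz in $\mathcal O$.} We follow Serrin \cite{Ser}. Put $\mathcal CG=\nabla\Div G-(\nabla\Div G)^\top$. The vorticity $\Omega=\nabla u-(\nabla u)^\top$ satisfies
\begin{equation}\label{vort}
(\partial_t-\Delta)\Omega=\mathcal C(\tau-u\otimes u),\qquad\Delta u=\Div\Omega.
\end{equation}
Near a point of $\mathcal O$, we cut off $\tau-u\otimes u$ and write $\Omega$ as the corresponding heat potential plus a caloric function. The latter is smooth, also up to $t=0$. Since $\tau-u\otimes u$ is bounded there, we get $\Omega\in L^\infty_t\sC^0$ and $u\in L^\infty_t\sC^1$ locally. Then $\tau-u\otimes u\in L^\infty_t\sC^{2/3}$, and the same argument gives $u\in L^\infty_t\sC^{5/3}$ locally in $\mathcal O$.

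Let $\mathcal A_T$ be the set of points from which an integral curve starts and stays in $\mathcal O$ on $[0,T]$. By the Cauchy--Lipschitz theorem, these curves are unique, $\mathcal A_T$ is open, and
\[
\mathcal R_T=\{(t,X(t,a)):0\le t\le T,\ a\in\mathcal A_T\}
\]
is open in $[0,T]\times\tor$. By Lemma \ref{lem:ae}, $\mathcal A_T$ has full measure. The flow is injective on $\mathcal A_T$ and preserves volume, so every time slice of $\mathcal R_T$ has full measure.

\emph{Step 2. Higher derivatives.} Suppose that $\psi,\nabla u\in L^\infty_t\sC^s$ locally in $\mathcal R_T$ for some $s\in\frac23+\frac12\mathbb N_0$. We show the same for $s+\frac12$.

Take $\chi_0\in C_c^\infty(\mathcal A_T)$ and define $\chi$ by $\chi\circ X=\chi_0$. Then $\chi\in L^\infty_t\sC^{s+1}$ and $\partial_t\chi=-u\cdot\nabla\chi\in L^\infty_t\sC^s$. Let $\tilde u$ and $\tilde\psi$ be the products of $u$ and $\psi$ with a smooth cut-off which is supported in $\mathcal R_T$ and equals one near $\supp\chi$. By \eqref{vort} and the product rule, both
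\[
(\partial_t-\Delta)(\chi\Omega)-\mathcal C(\chi\tau)\qquad\text{and}\qquad\Delta(\chi\nabla u)-\nabla\Div(\chi\Omega)
\]
belong to $L^\infty_t\sC^{s-1}$. With $\phi=\chi\psi$, it follows that
\begin{equation}\label{gradu}
\chi\nabla u-\mathcal S\tau(\phi)\in L^\infty_t\sC^{s+1},\qquad\mathcal S=\nabla\Delta^{-1}\Div(\partial_t-\Delta)^{-1}\mathcal C.
\end{equation}
Here the heat equation is solved with zero datum. The operator $\mathcal S$ is bounded on $L^\infty(0,t;\sC^\alpha)$ for every $\alpha$, uniformly in $t\le T$.

Since $\chi$ is transported by the flow, \eqref{FP}, \eqref{para} and \eqref{gradu} give
\begin{equation}\label{phieq}
\partial_t\phi+\tilde u\cdot\nabla\phi-\cL\phi=-\Div_q\Big(\big(T_{\nabla\tilde u}\phi+T_{\tilde\psi}\mathcal S\tau(\phi)+G_0\big)q\Big)
\end{equation}
with $G_0\in L^\infty_t\sC^{s+1/2}(L^2_M)$.

Let $\alpha\in\{s,s+\frac12\}$. The flow of $\tilde u$ consists of $\sC^{s+1}$ diffeomorphisms, so composition with it preserves $\sC^\alpha$. Along this flow, the equation $\partial_th+\tilde u\cdot\nabla h-\cL h=-\Div_qG$ has coefficients independent of the particle. Applying \eqref{basic} to derivatives and differences in the particle label gives
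\[
\|h(t)\|_{\sC^\alpha(L^2_M)}^2\le C\|h(0)\|_{\sC^\alpha(L^2_M)}^2+C\int_0^t\|G\|_{\sC^\alpha(L^2_M)}^2\dd t'.
\]
Thus \eqref{phieq} has the form $\phi=\phi_0+\Lambda\phi$, where $\phi_0\in L^\infty_t\sC^{s+1/2}(L^2_M)$ and the linear operator $\Lambda$ satisfies
\[
\|\Lambda h(t)\|_{\sC^\alpha(L^2_M)}^2\le C\int_0^t\|h\|_{L^\infty(0,t';\sC^\alpha(L^2_M))}^2\dd t'.
\]
Hence $\|\Lambda^k\|^2\le(CT)^k/k!$ for both values of $\alpha$. The case $\alpha=s$ shows that $\phi=\sum_k\Lambda^k\phi_0$. The case $\alpha=s+\frac12$ then shows that $\phi\in L^\infty_t\sC^{s+1/2}(L^2_M)$. By \eqref{gradu}, $\chi\nabla u$ has the same regularity, which completes the induction.

All $x$-derivatives of $u$ and $\psi$ are therefore locally bounded in $\mathcal R_T$. The weak continuity of $u$ in time now implies its continuity, and $\psi$ is continuous by \eqref{rep} and \eqref{lip}. The derivatives are continuous by interpolation. Since $\mathcal A_T=\bigcup_{T'>T}\mathcal A_{T'}$, every point of $\mathcal R_T$ is regular.
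\end{proof}

The existence proof below follows Masmoudi \cite{M13} in separating the Stokes response to the stress and in using the biting lemma. Theorem \ref{thm:diff} takes the place of his transport equation for a defect measure.

\begin{proof}[Proof of Theorem \ref{thm:exist}]
If $d=2$, any weak solution has $u\in L^4(Q_T)$, $\pi\in L^2(Q_T)$ and $\partial_tu\in L^2_tH^{-1}_x$. So $\varphi u$ is an admissible test function, and \eqref{LEI} holds with equality. We now construct a suitable solution for $d=2,3$. We work on $(0,T)$, and a diagonal argument gives a solution on $(0,\infty)$.

\emph{Step 1. Approximation.} Let $J_n$ be convolution with $\omega_{1/n}$. We solve
\[
\partial_tu_n+J_nu_n\cdot\nabla u_n+\nabla\pi_n=\Delta u_n+\Div J_n\tau_n,\qquad\Div u_n=0,\qquad u_n(0)=u_0.
\]
Here $\tau_n=\tau(\psi_n)$, and $\psi_n$ is given by \eqref{rep} for the field $J_nu_n$, whose flow we call $X_n$.

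To do so, take a solenoidal $v\in L^2(Q_T)$, form $\psi$ from $J_nv$, and solve the linear fluid equation with drift $J_nv$. This defines a continuous and compact map $v\mapsto u$ on the solenoidal fields in $L^2(Q_T)$. If $v=su$ with $s\in[0,1]$, then \eqref{entropy} gives
\[
\frac{\mathrm d}{\mathrm dt}\int\Big(\frac{|v|^2}2+sS(\psi)\Big)+\int\big(|\nabla v|^2+sI(\psi)\big)=0.
\]
Schaefer's theorem provides a solution. By the same identity, $u_n$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$, and $\tau_n$ and $S(\psi_n)$ are bounded in $L^2(Q_T)$.

We pass to subsequences without comment. Then $u_n\to u$ weakly in $L^2_tH^1_x$ and strongly in $L^3(Q_T)$, $\tau_n\rightharpoonup\tau^*$ in $L^2$, $\pi_n\rightharpoonup\pi$ in $L^{3/2}$, and $X_n\to X$ in measure. The limit solves \eqref{NS} with stress $\tau^*$. Define $\psi$ from $u$ by \eqref{rep}, and put
\[
\kappa_n=(\nabla J_nu_n)\circ X_n,\qquad g_n=\psi_n\circ X_n,\qquad\kappa=\nabla u\circ X,\qquad g=\psi\circ X.
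\]

\emph{Step 2. Removal of concentrations.} We first record a consequence of Section \ref{sec:FP}. If the functions $a\mapsto\|k_n(\cdot,a)\|_2^2$ are equi-integrable, then so are the functions $|\tau(\Psi[k_n,\psi_0])|^2$ of $(t,a)$. Indeed, they are bounded on $\{\|k_n\|_2\le N\}$ by \eqref{exp}. By \eqref{entropy}, their integral over the complement is uniformly small for large $N$.

By the biting lemma \cite{BaM}, there are sets $\mathcal G_n\subset\tor$ with $|\mathcal G_n|\to1$ such that $\|\kappa_n\|_2^2\mathbf 1_{\mathcal G_n}$ is equi-integrable. Let
\[
\sigma_n=\tau_n\mathbf 1_{X_n(t,\mathcal G_n)}-\tau^*.
\]
Then $|\sigma_n|^2$ is equi-integrable, $\sigma_n\rightharpoonup0$ in $L^2$, and $\tau_n-\tau^*-\sigma_n\to0$ in $L^{3/2}$.

Let $z_n$ solve the time-dependent Stokes system with force $\Div J_n\sigma_n$ and zero datum, and put $e_n=J_n\nabla z_n$. The map from the stress to the velocity gradient in this system is bounded on $L^s(Q_T)$ for $1<s<\infty$. Hence $|e_n|^2$ is equi-integrable, $e_n\rightharpoonup0$ in $L^2$, and $\nabla(u_n-u-z_n)\to0$ in $L^{3/2}$. Moreover, $z_n\to0$ in $L^2$. Testing the Stokes system with $\varphi z_n$ shows that
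\[
\iint\varphi\big(|\nabla z_n|^2+J_n\sigma_n:\nabla z_n\big)\to0\qquad\text{for }\varphi\in C_c^\infty(Q_T).
\]
We move $J_n$ to the other factor and use Jensen's inequality. It follows that
\begin{equation}\label{divcurl}
|e_n|^2+\sigma_n:e_n\rightharpoonup\Theta\le0\qquad\text{in }L^1(Q_T).
\end{equation}

\emph{Step 3. Strong convergence.} Set $\tilde e_n=e_n\circ X_n$ and $\tilde g_n=\Psi[\kappa+\tilde e_n,\psi_0]$. We have $\kappa_n-\kappa-\tilde e_n\to0$ in $L^{3/2}$. By the weak continuity in Theorem \ref{thm:FP}, the map $k\mapsto\Psi[k,\psi_0(a)]\in L^2(0,T;L^2_M)$ is uniformly continuous for the $L^1$ distance on bounded sets of $L^2(0,T)$, uniformly in $a$. Thus $g_n-\tilde g_n\to0$ in measure, with values in $L^2_M$. By equi-integrability,
\[
\tau(\tilde g_n)-\sigma_n\circ X_n\to\tau^*\circ X\qquad\text{in }L^2.
\]
We apply Theorem \ref{thm:diff} to $\tilde g_n$ and $g$, which have the same initial value. We integrate \eqref{storage} against the weight $\varpi=\mathbf 1_{\{\|\kappa\|_2\le K\}}\exp(-C\int_0^t(1+|\kappa|^2))$ and obtain
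\[
\iint\varpi\,\frac{|\tilde e_n|^2}2\le\iint\varpi\Big(\big(\tau(\tilde g_n)-\tau(g)\big):\tilde e_n+|\tilde e_n|^2\Big)\longrightarrow\iint\varpi\,\Theta\circ X\le0.
\]
The limit follows from \eqref{divcurl}, Section \ref{sec:flow} and $\tilde e_n\rightharpoonup0$. As $K$ is arbitrary, $\tilde e_n\to0$ in measure. Hence $\kappa_n\to\kappa$ in $L^1$, and $\psi_n\to\psi$ in measure with values in $L^2_M$. In particular $\tau^*=\tau(\psi)$, so $(u,\psi)$ is a weak solution.

\emph{Step 4. The local energy inequality.} We test the equation for $u_n$ with $\varphi u_n$. Every term converges or is lower semicontinuous by Step 1, except for the work of the stress. By \eqref{entropy}, this term equals
\[
\iint\varphi J_n\tau_n:\nabla u_n=\iint\Big(\varphi I(\psi_n)-S(\psi_n)(\partial_t\varphi+J_nu_n\cdot\nabla\varphi)\Big)-\int S(\psi_0)\varphi(0)+o(1).
\]
On non-negative functions in $L^2_M$, the functional $S$ is continuous and $I$ is lower semicontinuous. Thus $S(\psi_n)\rightharpoonup S(\psi)$ in $L^2$, and Fatou's lemma applies to $I(\psi_n)$. Using \eqref{entropy} for $\psi$, we see that the lower limit is at least $\iint\varphi\,\tau(\psi):\nabla u$. This proves \eqref{LEI}.
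\end{proof}

We close with a consequence for the local solutions of \cite{M08}.

\begin{corollary}
Let $(\bar u,\bar\psi)$ be a solution on $[0,T_{\max})$ with data \eqref{data}, such that
\[
\bar u\in C([0,T];H^s),\qquad\bar\psi\in C([0,T];H^s(\tor;L^2_M))\cap L^2(0,T;H^s(\tor;H^1_M))
\]
for all $s$ and all $T<T_{\max}$. Then every suitable weak solution with the same data agrees with it on $[0,T_{\max})$. If $T_{\max}<\infty$, there is a closed null set $\Sigma\subset\tor$ such that $\bar u$, $\bar\psi$ and all their $x$-derivatives converge locally uniformly in $\tor\setminus\Sigma$ as $t\uparrow T_{\max}$.
\end{corollary}

\begin{proof}
Let $(u,\psi)$ be suitable, with flow $X$, and put $v=u-\bar u$. For a.e.\ particle, $\bar g=\bar\psi\circ X$ satisfies the hypothesis of Theorem \ref{thm:diff} with $\bar\kappa=\nabla\bar u\circ X$ and $f=(v\cdot\nabla\bar\psi)\circ X$. Inequality \eqref{LEI} with $\varphi$ independent of $x$ and the equations for $u$ and $\bar u$ give, in integrated form,
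\[
\frac{\mathrm d}{\mathrm dt}\int\frac{|v|^2}2+\int\big(\nabla v+\tau(\psi)-\tau(\bar\psi)\big):\nabla v\le\|\nabla\bar u\|_{L^\infty}\int|v|^2.
\]
We add \eqref{storage}, integrated over all particles. Gronwall's lemma shows that $\int(|v|^2+\cH(\psi|\bar\psi))\dd x$ vanishes on $[0,T]$ for each $T<T_{\max}$. The second assertion now follows from Theorems \ref{thm:exist} and \ref{thm:main}, with $\Sigma$ the slice of the singular set at time $T_{\max}$.
\end{proof}

\end{document}
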